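# Ricci limit spaces whose topological dimension exceeds their essential dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete manifold of positive Ricci curvature whose asymptotic cones have essential dimension $n$ and topological dimension $n+1$. Their regular set is a smooth $n$-manifold, and their singular set is homeomorphic to $\mathbb R^{n+1}$. The excess of the topological dimension can grow linearly in $n$. We also construct compact Ricci limit spaces with nonzero homology in a degree above their essential dimension.

## 1. Introduction

A Ricci limit space is a pointed Gromov–Hausdorff limit of complete manifolds of fixed dimension with a uniform lower Ricci bound. With a renormalized limit measure it is an $\mathrm{RCD}(K,N)$ space. By Colding–Naber [CN], and by Bruè–Semola [BS] for all $\mathrm{RCD}(K,N)$ spaces, there is an integer $n$ such that at almost every point all tangent cones are $\mathbb R^n$. This is the *essential dimension*, also called the rectifiable or analytic dimension. We call such points regular and the others singular.

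Does $n$ control the dimension of the whole space? Santos-Rodríguez [SR] met this problem in his study of isometry groups. He remarked that there seemed to be no relationship between $n$ and either the Hausdorff or the topological dimension. The following is known.

- The three dimensions agree for noncollapsed spaces [CC, DG, KM]. By Brena–Gennaioli [BG], this covers all $\mathrm{RCD}(K,N)$ spaces whose reference measure is a Hausdorff measure.
- If $n=1$ (Kitabeppu–Lakzian [KL]) or $n=2$ (Bruè–Deng [BD]), the space is a topological $n$-manifold, possibly with boundary.
- The essential dimension is lower semicontinuous (Kitabeppu [K]). The isometry group has dimension at most $n(n+1)/2$ (Núñez-Zimbrón, Santos-Rodríguez and Zamora [NSZ]).
- Pan and Wei [PW] showed that the singular set can have larger *Hausdorff* dimension than the regular set, answering a question of Cheeger and Colding. The effect is metric: their space has $n=2$ and is homeomorphic to a half-plane.
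- Hupp–Naber–Wang [HNW] and Zhou [Z1, Z2] found limit spaces with no manifold points. The spaces in [Z1] embed in $n$-manifolds with empty interior, so their topological dimension is *less* than $n$.

To my knowledge, the inequality $\dim_{\rm top}\le n$ had been neither proved nor disproved for any $n\ge3$. We show that it is false. Throughout, $\alpha=1/54$.

**Theorem A.** *For every sufficiently large $n\equiv1\pmod 4$ there is a complete Riemannian manifold with $\operatorname{Ric}>0$ whose asymptotic cones are all homothetic to one space $X$ with the following properties.*

1. *The regular set of $X$ is open and dense, and is a smooth Riemannian $n$-manifold.*
2. *The singular set of $X$ is bi-Lipschitz equivalent to $(\mathbb R^{n+1},|x-x'|^{1-\alpha})$.*

*Thus $X$ has essential dimension $n$ and topological dimension $n+1$.*

**Theorem B.** *For the same $n$, there are closed manifolds of a fixed dimension $N$, with $\operatorname{Ric}\ge-1$, converging to a compact space $\widehat X$ of essential dimension $n$ that retracts onto an embedded $(n+1)$-torus. In particular,*
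$$H_{n+1}(\widehat X;\mathbb Z)\ne0,\qquad H^{n+1}(\widehat X;\mathbb R)\neq0 .$$
*Moreover, $\widehat X$ is a Gromov–Hausdorff limit of $\mathrm{RCD}(-1,N)$ spaces that are compact topological $n$-manifolds with boundary.*

**Corollary C.** *There is $c>0$ such that, for all positive integers $n,\ell$ with $n\le \ell\le(1+c)n$, some complete manifold with $\operatorname{Ric}>0$ has an asymptotic cone of essential dimension $n$ and topological dimension $\ell$.*

So the inequality fails even up to an additive constant. Theorem B also shows that topological dimension is not lower semicontinuous on $\mathrm{RCD}(K,N)$ spaces. Finally, the differential forms of Gigli's calculus [G] vanish in degrees above $n$, so they cannot compute the real cohomology of $\widehat X$.

**Idea of the proof.** The regular set is a submanifold $\Omega$ of codimension two in $(0,\infty)\times\mathbb R^{2q}$, so $n=2q-1$. Its slices are periodic lifts of spaces of closed planar polygons. They become finer as the first coordinate $r$ tends to $0$, and they accumulate on the whole boundary $\mathbb R^{2q}$.

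The defining function of $\Omega$ is nearly a Laplace eigenfunction in many variables. As a result, the negative curvature in the Gauss equation is small outside two kinds of bad regions. Two explicit conformal corrections and a weight repair those regions, and a conformal factor $r^{-\alpha}$ pays for the remaining error.

The factor $r^{-\alpha}$ and the slowly growing spheres that accompany it follow [PW]. We also use Morse theory for polygon spaces (compare [FS]), the time change of weighted manifolds [S], and the realization of weights by small spheres [L].

## 2. The submanifold

We identify $\mathbb C$ with $\mathbb R^2$ and use its real inner product.

Fix a smooth $\vartheta:[0,1]\to[0,\pi/2]$ that equals $0$ on $[0,\frac14]$, equals $\pi/2$ on $[\frac34,1]$, and has $\vartheta'>0$ in between. Let $q\ge5$ be odd. For $y,y'\in\mathbb R^q$ put
$$U(y)=\frac1q\sum_{l=1}^q e^{iy_l},\qquad G(s,y,y')=\cos\vartheta(s)\,U(y)+\sin\vartheta(s)\,U(y').$$
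Let $P=G^{-1}(0)\subset[0,1]\times\mathbb R^{2q}$. The lattice $(2\pi\mathbb Z)^{2q}$ acts cocompactly on $P$.

**Lemma 1.** *The differential $dG$ has rank two along $P$. The $(2q-1)$-manifold with boundary $P$ is connected, and every level of $s$ in $P$ is nonempty.*

*Proof.* Suppose $d\langle G,\mathbf e\rangle=0$ at a point of $P$, for some unit $\mathbf e\in\mathbb C$. Then every exponential with nonzero coefficient in $G$ equals $\pm\mathbf e$. Since $q$ is odd, an average of $q$ such terms is a nonzero real multiple of $\mathbf e$. If $\vartheta\in\{0,\pi/2\}$, this contradicts $G=0$. Otherwise $\vartheta'>0$, and the equations $G=0$ and $\partial_s\langle G,\mathbf e\rangle=0$ force $U(y)=U(y')=0$, again a contradiction.

The critical points of $s|_P$ are the points where $d_{(y,y')}G$ has rank less than two. At these points all $2q$ exponentials are collinear. They lie in countably many two-dimensional planes, so they form a closed nowhere dense subset of $P$. By Sard's theorem, the regular levels of $s$ therefore have dense union.

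Choose $y_0$ with $U(y_0)=0$. Every level meets the segment $[0,1]\times\{(y_0,y_0)\}\subset P$. It remains to show that each regular level is connected.

Fix a regular $s$ and write $G=\sum_{l=1}^{2q}a_le^{iy_l}$. Here $a_l\ge0$ and $\sum a_l\ge q\max a_l$. Consider $|G|^2$ on the torus $\mathbb R^{2q}/(2\pi\mathbb Z)^{2q}$. At a critical point with $G\neq0$, we have $e^{iy_l}=\pm G/|G|$ whenever $a_l>0$. The set $I$ of these indices with the plus sign carries more than half of $\sum a_l$. Hence $|I|>q/2$, so $|I|\ge3$. If $v$ is supported in $I$ and $\sum a_lv_l=0$, then
$$\operatorname{Hess}|G|^2(v,v)=-2|G|\sum a_lv_l^2 .$$
So the Hessian is negative definite on a subspace of dimension at least two.

Perturb $|G|^2$ slightly in $C^2$ to make it Morse outside a tubular neighbourhood of its zero set. This shows that the torus is obtained from that neighbourhood by attaching handles of index at least two. The same holds after lifting to $\mathbb R^{2q}$. Such handles have connected attaching regions and cannot join different components. Since $\mathbb R^{2q}$ is connected, so is the lifted zero set. ∎

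Define $\chi(s)=\cos\vartheta(s)$ on $[0,1]$, $\chi(s)=\sin\vartheta(s+1)$ on $[-1,0]$, and $\chi=0$ elsewhere. Then $\chi$ is smooth and $\sum_{j\in\mathbb Z}\chi(s-j)^2=1$.

Let $\psi$ be the square of a smooth function with values in $[0,1]$ that equals $1$ on $[-1,1]$ and has compact support in $(-2,2)$. Then $|\psi'|\le C\psi^{1/2}$.

Let $\delta>0$ be small, to be fixed in Proposition 5, and assume
$$q\ge\delta^{-4}.$$
Choose frequencies $k_j$, $j\in\mathbb Z$, with
$$\left|\frac{\delta e^{\delta j}}{\sqrt q}\,k_j-1\right|\le\delta. \tag{1}$$
For $x\in\mathbb R^{2q}$, let $x^{(j)}\in\mathbb R^q$ consist of the first $q$ coordinates if $j$ is even, and of the last $q$ if $j$ is odd. For $r>0$ put
$$t=\delta^{-1}\log r,\qquad \chi_j=\chi(t-j),\qquad \psi_j=\psi(t-j),\qquad U_j(x)=U(k_jx^{(j)}).$$
Define three functions of $(r,x)$:
$$F=\sum_j\chi_jU_j(x),\qquad \tau=\sum_j\chi_j^2\,U_j(2x),\qquad W=(\psi_jU_j(x))_{j\in\mathbb Z}\in\ell^2 .$$
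Note that $|\tau|\le1$ and that locally $W$ has at most four nonzero components.

Set $\Omega=F^{-1}(0)\subset(0,\infty)\times\mathbb R^{2q}$. The map
$$\Phi_j(r,x)=\big(t-j,\;k_jx^{(j)},\;k_{j+1}x^{(j+1)}\big)$$
identifies the *slab* $\Omega\cap\{j\le t\le j+1\}$ with $P$. Thus $\Omega$ is a connected manifold of dimension $n=2q-1$.

For $\varepsilon=e^{\delta J}$ with $J\in\mathbb Z$, let $B$ be the paraboloid
$$B=\{(\xi,r)\in\mathbb R^{q+1}\times\mathbb R:\ r=\varepsilon+|\xi|^2/(4\varepsilon)\}.$$
Its metric is
$$(1-\varepsilon/r)^{-1}dr^2+4\varepsilon(r-\varepsilon)g_{S^q}. \tag{2}$$
The product $Y=B\times\mathbb R^{2q}$ has nonnegative sectional curvature. We regard $F,\tau,W$ as functions on $Y$ and put
$$M=M_\varepsilon=F^{-1}(0)\subset Y .$$
Lemma 2 will show that $M$ is a smooth submanifold of dimension $D=3q-1$. Let $g$ be its induced metric.

## 3. The curvature estimate

**Conventions.** In this section, $C$ and the constants in $O(\cdot)$ depend only on $\vartheta$ and $\psi$. In particular, they do not depend on $q$, $\delta$ or $\varepsilon$.

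All estimates are pointwise. When estimating at a point with $r=r_0$, **we multiply the metric of $Y$ by the constant $(\delta r_0)^{-2}$**. This does not change Hessians or Ricci tensors as bilinear forms. Bilinear forms are measured in operator norm. We write
$$L=q^{-1}\Delta_Y,\qquad L_M=q^{-1}\Delta_M .$$
Derivatives without a subscript are taken on $Y$.

Before rescaling, (2) shows that $r^2\operatorname{Hess}\log r$ has the eigenvalue $\frac12$ with multiplicity $q$, and the radial eigenvalue $\frac{3\varepsilon}{2r}-1\in[-1,\frac12]$. After rescaling, therefore,
$$|dt|^2=1-\varepsilon/r,\qquad|\operatorname{Hess}t|\le\delta,\qquad Lt=\delta/2+O(\delta/q). \tag{3}$$

For $|t-j|\le2$, write $(\delta r_0k_j)^2=q\mu_j$. By (1), $\mu_j=1+O(\delta)$, and we take $\delta$ small enough that $\frac12\le\mu_j\le2$. The Hessian of $U_j$ is diagonal in the $x$-coordinates, and
$$|U_j|\le1,\qquad |dU_j|^2\le\mu_j,\qquad|\operatorname{Hess}U_j|\le\mu_j,\qquad LU_j=-\mu_jU_j. \tag{4}$$
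The same holds for $U_j(2x)$ with $4\mu_j$ in place of $\mu_j$. Consequently,
$$F,\ \tau,\ W,\ \text{their differentials and their Hessians are }O(1). \tag{5}$$
These maps locally take values in spaces of real dimension at most eight. So their differentials are also $O(1)$ in Hilbert–Schmidt norm.

Since $dt\perp dU_j$, any smooth function $a$ satisfies
$$L(a(t)U_j)=\big(-\mu_ja+a'Lt+q^{-1}a''|dt|^2\big)U_j. \tag{6}$$

**Lemma 2.** *There is $\kappa=\kappa(q,\delta)\in(0,1]$, independent of $\varepsilon$, such that the function*
$$\sigma=1+\kappa-|\tau|^2$$
*satisfies $|d\langle F,\mathbf e\rangle|^2\ge\sigma/9$ on $M$, for every unit $\mathbf e\in\mathbb C$.*

*Proof.* For $j\le t\le j+1$,
$$|d\langle F,\mathbf e\rangle|^2=(1-\varepsilon/r)\langle\partial_sG,\mathbf e\rangle^2+q\mu_j|\partial_y\langle G,\mathbf e\rangle|^2+q\mu_{j+1}|\partial_{y'}\langle G,\mathbf e\rangle|^2 .$$
Where $\partial_sG\ne0$ we have $t\ge J+\frac14$, so $1-\varepsilon/r\ge1-e^{-\delta/4}$. By Lemma 1 and periodicity, the displayed quantity is at least some $\kappa(q,\delta)\in(0,1]$.

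Write $\mathbf e=e^{i\theta}$. The last two terms alone equal
$$\sum_j\frac{\chi_j^2\mu_j}{q}\sum_{l=1}^q\sin^2(k_jx^{(j)}_l-\theta)\ \ge\ \frac{1-\langle\tau,e^{2i\theta}\rangle}4\ \ge\ \frac{1-|\tau|^2}{8}.$$
The two lower bounds together prove the lemma. ∎

No constant $C$ below depends on $\kappa$. Define
$$Z=(|W|^2+\delta^4)^{1/2},\qquad T=|\tau|^2/\sigma,\qquad E=Z+T .$$
We have $\delta^2\le Z\le C$, $\sigma\le2$ and $1/\sigma\le1+T$. Hence
$$Z/\sigma+Z/\sqrt\sigma+Z(1+T)\le CE,\qquad 1/q\le\delta^2Z. \tag{7}$$

**Lemma 3.** *On $M$ we have $\operatorname{Ric}_M\ge-Cq\delta E\,g$. Every smooth function $\varphi$ on $Y$ satisfies*
$$|\operatorname{Hess}_M\varphi|\le|\operatorname{Hess}\varphi|+C\sigma^{-1/2}|d\varphi|, \tag{8}$$
$$|L_M\varphi-L\varphi|\le 2q^{-1}|\operatorname{Hess}\varphi|+C\delta Z\sigma^{-1/2}|d\varphi|. \tag{9}$$

*Proof.* We have $\psi_j=1$ on the support of $\chi_j$. So (3) and (6) give $LF=-F+O(\delta|W|)$, and $|LF|\le C\delta Z$ on $M$.

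The second fundamental form satisfies $dF(\mathrm{II}(v,v'))=-\operatorname{Hess}F(v,v')$. Since the codimension is two, its trace $H$ satisfies $dF(H)=-qLF+O(1)$. By Lemma 2, the inverse of $dF$ on the normal space has norm at most $3\sigma^{-1/2}$. With (5) and (7), this gives
$$|\mathrm{II}|\le C\sigma^{-1/2},\qquad |H|\le Cq\delta Z\sigma^{-1/2}.$$
Now (8) and (9) follow from $\operatorname{Hess}_M\varphi=\operatorname{Hess}\varphi+d\varphi(\mathrm{II})$.

Let $v$ be a unit tangent vector, and let $A_1,A_2$ be the shape operators of an orthonormal normal frame. Since $Y$ has nonnegative sectional curvature, the Gauss equation gives
$$\operatorname{Ric}_M(v,v)\ge\langle H,\mathrm{II}(v,v)\rangle-|A_1v|^2-|A_2v|^2\ge-\frac{C(q\delta Z+1)}\sigma\ge-Cq\delta E .$$
∎

The next lemma supplies functions whose Laplacians compensate for this negative curvature.

**Lemma 4.** *On $M$,*
$$L_Mt\ge\delta/3-C\delta E, \tag{10}$$
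$$-L_MZ\ge Z/2-C\delta^2-C\delta E, \tag{11}$$
$$|d\log\sigma|^2\le CT,\qquad L_M\log\sigma\ge T-C\delta^2. \tag{12}$$

*Proof.* Estimate (10) follows from (3), (7) and (9).

For (11), note that $|\psi_j'U_j|\le C\psi_j^{1/2}|U_j|\le C|W|^{1/2}$. Hence (6) and (9) give $L_MW=-W+R$, where
$$|R|\le C\delta|W|^{1/2}+C/q+C\delta E\le Z/2+C\delta^2+C\delta E .$$
By the chain rule and (5),
$$-L_MZ\ge-\frac{\langle W,L_MW\rangle}{Z}-\frac{C}{qZ}\ge\frac{|W|^2}{Z}-|R|-C\delta^2 .$$
Since $|W|^2/Z\ge Z-\delta^2$, this proves (11).

For (12), we first show that
$$|d\sigma|\le C|\tau|\sqrt\sigma. \tag{13}$$
This is clear where $\tau=0$. At any other point, let $\mathbf e$ be the value of $\tau/|\tau|$ there. Keeping $\mathbf e$ fixed, put
$$u_j=1-\langle U_j(2x),\mathbf e\rangle\in[0,2],\qquad u=1-\langle\tau,\mathbf e\rangle=\sum_j\chi_j^2u_j .$$
The inequality $\sin^2\le2(1-\cos)$ gives $|du_j|^2\le Cu_j$ for the relevant $j$. Therefore
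$$|du|\le C\sum_j\chi_j\sqrt{u_j}\le C\sqrt u .$$
At the chosen point, $u=1-|\tau|\le\sigma$ and $d\sigma=2|\tau|\,du$. This proves (13), and with it the first part of (12).

The computation in (6), applied to $U_j(2x)$, gives $L\tau=-4\tau+O(\delta)$. Thus
$$L\sigma\ge8|\tau|^2-C\delta|\tau|-C/q .$$
Use (9), (13) and $|\operatorname{Hess}\sigma|\le C$ to pass to $M$:
$$L_M\sigma\ge8|\tau|^2-C\delta|\tau|-C/q\ge7|\tau|^2-C\delta^2 .$$
It follows that
$$L_M\log\sigma\ge7T-C\delta^2/\sigma-CT/q .$$
Since $1/\sigma\le1+T$, the right side is at least $T-C\delta^2$ when $\delta$ is small. ∎

For $\beta\in(0,1)$ define
$$w=-\alpha\log r+\beta(Z-\log\sigma),\qquad f=5q\beta^2|W|^2,$$
and on $M$ put
$$\tilde g=e^{2w}g,\qquad \tilde f=f+(D-2)w .$$
As functions of $(r,x)$, both $w$ and $\tilde f$ are independent of $\varepsilon$.

**Proposition 5.** *There are constants $\beta,\delta>0$ such that, for every odd $q\ge\delta^{-4}$, all frequencies satisfying (1), and every $\varepsilon\in e^{\delta\mathbb Z}$,*
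$$\operatorname{Ric}_{\tilde g}+\operatorname{Hess}_{\tilde g}\tilde f\ \ge\ \frac{\alpha q}{12r^2}\,g .$$
*Here $g$ is the original, unrescaled metric.*

*Proof.* The standard conformal change formulas on $M$ are
$$\operatorname{Ric}_{\tilde g}=\operatorname{Ric}_M-(D-2)(\operatorname{Hess}_Mw-dw^2)-\big(\Delta_Mw+(D-2)|dw|_g^2\big)g,$$
$$\operatorname{Hess}_{\tilde g}\varphi=\operatorname{Hess}_M\varphi-dw\otimes d\varphi-d\varphi\otimes dw+\langle dw,d\varphi\rangle_g\, g .$$
Taking $\varphi=\tilde f$ and adding, we obtain
$$\begin{aligned}\operatorname{Ric}_{\tilde g}+\operatorname{Hess}_{\tilde g}\tilde f={}&\operatorname{Ric}_M-(\Delta_Mw)g+\big[\operatorname{Hess}_Mf-(D-2)dw^2\big]\\&+\big[\langle dw,df\rangle_g\, g-dw\otimes df-df\otimes dw\big].\end{aligned} \tag{14}$$
We evaluate on a unit tangent vector $v$ of the rescaled metric and divide by $q$.

The first term contributes at least $-C\delta E$, by Lemma 3.

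Since $\log r=\delta t$, Lemma 4 shows that the second term contributes
$$-L_Mw\ge\frac{\alpha\delta^2}3+\frac\beta2E-C\beta\delta^2-C\delta E .$$

For the first bracket, (5), (7) and (8) give
$$q^{-1}\operatorname{Hess}_Mf(v,v)=10\beta^2\big(|dW(v)|^2+\langle W,\operatorname{Hess}_MW(v,v)\rangle\big)\ge10\beta^2|dW(v)|^2-C\beta^2E .$$
Also $D-2\le3q$ and $|dZ(v)|\le|dW(v)|$. So (12) gives
$$q^{-1}(D-2)\,dw(v)^2\le9\alpha^2\delta^2+9\beta^2|dW(v)|^2+C\beta^2T .$$
The first bracket therefore contributes at least $-9\alpha^2\delta^2-C\beta^2E$.

Finally, $|dw|\le C(1+T)$ and $|df|\le Cq\beta^2Z$. By (7), the second bracket contributes at least $-C\beta^2E$.

Altogether,
$$q^{-1}(\operatorname{Ric}_{\tilde g}+\operatorname{Hess}_{\tilde g}\tilde f)(v,v)\ge\Big(\frac\alpha3-9\alpha^2-C\beta\Big)\delta^2+\Big(\frac\beta2-C\beta^2-C\delta\Big)E,$$
with $C$ independent of $\beta$. For $\alpha=1/54$ we have $\alpha/3-9\alpha^2=\alpha/6$. Choose $\beta$ with $C\beta\le\alpha/12$. Then choose $\delta$ small enough for the preceding lemmas and with $C\delta\le\beta/4$. The right side is now at least $\alpha\delta^2/12$. Undoing the rescaling proves the proposition. ∎

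## 4. Positive Ricci curvature

Fix $\beta,\delta,q,\kappa$ as above. From now on, the constants implicit in $\lesssim$ and $\asymp$ may depend on these parameters, but not on $\varepsilon$, on $j$, or on the point.

Since $Z\ge\delta^2$ and $\kappa\le\sigma\le2$, estimates (3), (5) and (8) give, in the original metric,
$$e^w\asymp r^{-\alpha},\qquad e^{-\tilde f}\asymp r^{(D-2)\alpha},\qquad|dw|+|d\tilde f|\lesssim r^{-1},\qquad|\operatorname{Hess}_M\tilde f|\lesssim r^{-2}. \tag{15}$$
Choose an integer $m\ge2$, independent of $\varepsilon$, so large that
$$\frac1m\,d\tilde f^2\le\frac{\alpha q}{24r^2}\,g,\qquad \gamma:=\frac{(D-2)\alpha}{m}<\frac12 .$$
For $\eta>0$ define
$$\mathcal M_\varepsilon=\big(M_\varepsilon\times S^m,\ \tilde g+h^2g_{S^m}\big),\qquad h=\eta\,\varepsilon^{1-\alpha-\gamma}e^{-\tilde f/m}.$$

The Ricci tensor of this warped product has no mixed terms. Its horizontal part is
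$$\operatorname{Ric}_{\tilde g}+\operatorname{Hess}_{\tilde g}\tilde f-\frac1m\,d\tilde f^2,$$
which is positive by Proposition 5. On vertical unit vectors it equals
$$\frac{m-1}{h^2}+\frac1m\big(\Delta_{\tilde g}\tilde f-|d\tilde f|_{\tilde g}^2\big).$$
By (15), the second summand has absolute value $\lesssim r^{2\alpha-2}$. Since $r\ge\varepsilon$, we also have $h\lesssim\eta r^{1-\alpha}$. These constants do not depend on $\eta$. We can therefore fix $\eta$ so small that
$$\operatorname{Ric}_{\mathcal M_\varepsilon}>0\quad\text{for every }\varepsilon\in e^{\delta\mathbb Z}.$$

## 5. The limit spaces

The group $O(q+1)\times O(m+1)$ acts isometrically on $\mathcal M_\varepsilon$. Its orbit space is $\Omega_\varepsilon=\Omega\cap\{r\ge\varepsilon\}$, with the length metric $d_\varepsilon$ of
$$g_\varepsilon=e^{2w}\big((1-\varepsilon/r)^{-1}dr^2+|dx|^2\big).$$
We use this notation also for $\varepsilon=0$, with $\Omega_0=\Omega$. The orbit over $(r,x)$ has diameter
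$$\lesssim\varepsilon^{1/2}r^{1/2-\alpha}+\varepsilon^{1-\alpha-\gamma}r^\gamma. \tag{16}$$

**Lemma 6.** *Let $z=(r,x)$ and $z'=(r',x')$ lie in $\Omega_\varepsilon$, where $\varepsilon=0$ is allowed, and put $d=d_\varepsilon(z,z')$. Then*
$$d\lesssim(r+r'+|x-x'|)^{1-\alpha}, \tag{17}$$
$$|z-z'|\lesssim d\,(r^{1-\alpha}+d)^{\alpha/(1-\alpha)}. \tag{18}$$

*Proof.* Put $r_j=e^{\delta j}$. We first claim that two points in the $j$-th slab with $|x-x'|\lesssim r_j$ have distance $\lesssim r_j^{1-\alpha}$.

Their images under $\Phi_j$ are at bounded Euclidean distance. Since $P$ is a connected manifold on which a lattice of translations acts cocompactly, the images are joined in $P$ by a path of bounded length. By (1) and (15), the preimage of this path has $g_0$-length $\lesssim r_j^{1-\alpha}$.

We have $g_\varepsilon\lesssim g_0$ outside the collar $J\le t\le J+\frac14$, so only the slab $j=J$ needs further attention. Recall that $P$ is a product over $0\le s\le\frac14$. Replace $s$ by $\max(s,\frac14)$ along the path, and reconnect the endpoints by segments in the $r$-direction. These segments have $g_\varepsilon$-length $\lesssim\varepsilon^{1-\alpha}$, since $(1-\varepsilon/r)^{-1/2}$ is integrable at $r=\varepsilon$. This proves the claim.

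By Lemma 1 and periodicity, for all $x$ and $j$ there is a point $z_j(x)\in\Omega\cap\{t=j\}$ whose $\mathbb R^{2q}$-coordinate is within distance $\lesssim r_j$ of $x$. Let $j$ be least with $r_j\ge r+r'+|x-x'|$. Join $z$ to $z_j(x)$ through the points $z_i(x)$ on the intervening levels, and do the same for $z'$. Then join $z_j(x)$ to $z_j(x')$. By the claim, the total length is
$$\lesssim\sum_{i\le j}r_i^{1-\alpha}\lesssim r_j^{1-\alpha}.$$
This proves (17).

For (18), note that $g_\varepsilon\gtrsim r^{-2\alpha}(dr^2+|dx|^2)$. Along a path of length $\lambda$ from $z$, the function $r^{1-\alpha}$ changes by $\lesssim\lambda$. The Euclidean length of the path is therefore $\lesssim\lambda(r^{1-\alpha}+\lambda)^{\alpha/(1-\alpha)}$. ∎

In particular $\mathcal M_\varepsilon$ is connected. By (18), its bounded subsets are relatively compact, so it is complete.

**Lemma 7.** *The completion $X$ of $(\Omega,d_0)$ is homeomorphic to the Euclidean closure*
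$$\overline\Omega=\Omega\sqcup\mathcal S,\qquad\mathcal S=\{0\}\times\mathbb R^{2q}.$$
*On $\mathcal S$ we have $d_0\asymp|x-x'|^{1-\alpha}$. As $\varepsilon\to0$, the manifolds $\mathcal M_\varepsilon$, based at points whose $(r,x)$-coordinates tend to zero, converge to $(X,0)$ in the pointed Gromov–Hausdorff sense.*

*Proof.* Since $z_j(x)\to(0,x)$ as $j\to-\infty$, the Euclidean closure is as stated.

By (18), every $d_0$-Cauchy sequence converges in $\overline\Omega$. Conversely, a sequence in $\Omega$ that converges in $\overline\Omega$ is $d_0$-Cauchy. This is clear if the limit lies in the embedded manifold $\Omega$, and follows from (17) if it lies in $\mathcal S$. Interlacing shows that sequences with the same limit are equivalent. Hence $X$ is in natural bijection with $\overline\Omega$.

Both (17) and (18) extend to $X$. They show that the bijection is a homeomorphism. With $r=r'=0$, they give the assertion about $\mathcal S$.

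Every path in $\Omega$ has compact image, so $d_\varepsilon$ decreases pointwise to $d_0$ as $\varepsilon\downarrow0$. By Dini's theorem, the convergence is uniform on compact subsets of $\Omega\times\Omega$.

Now fix $j$ and let $\varepsilon\le r_j$. By (17), a point $(r,x)\in X$ with $r\le r_j$ is within $d_0$-distance $\lesssim r_j^{1-\alpha}$ of $z_j(x)$. The same holds for $d_\varepsilon$ if the point lies in $\Omega_\varepsilon$. Let first $\varepsilon\to0$ and then $j\to-\infty$. It follows that $\Omega_\varepsilon$ becomes dense in $X$, and that $|d_\varepsilon-d_0|\to0$ uniformly for pairs of points in $\Omega_\varepsilon\cap\{|z|\le R\}$, for every $R$.

By (18), balls of fixed radius about the base points lie in such sets. So $\Omega_\varepsilon\to X$, and (16) gives $\mathcal M_\varepsilon\to X$. ∎

### Proof of Theorem A

Let $n=2q-1$ and take $k_j=\sqrt q/(\delta e^{\delta j})$. Dilation of $(\xi,r,x)$ by $e^{2\delta}$ shifts $t$ by $2$ and preserves $F$, $\tau$ and $|W|$. By the definitions of $w$ and $h$, it induces a homothety $\mathcal M_\varepsilon\to\mathcal M_{e^{2\delta}\varepsilon}$ of ratio $\Lambda=e^{2\delta(1-\alpha)}$.

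Lemma 7 therefore shows that the rescalings $\Lambda^{-i}\mathcal M_1$, with a fixed base point, converge to $X$. Every positive scale factor is a power of $\Lambda$ times a number in $[1,\Lambda]$. Hence every asymptotic cone of $\mathcal M_1$ is homothetic to $X$. By Section 4, $\mathcal M_1$ has positive Ricci curvature.

The subset $\Omega\subset X$ is open and dense, and is a Riemannian $n$-manifold. Limit measures have full support, so the essential dimension is $n$.

The set $\mathcal S$ is bi-Lipschitz to $(\mathbb R^{n+1},|\cdot|^{1-\alpha})$. The latter space is homogeneous and isometric to its rescalings. By Arzelà–Ascoli, every tangent cone of $X$ at a point of $\mathcal S$ contains a homeomorphic copy of $\mathbb R^{n+1}$, and so is not $\mathbb R^n$. Thus $\mathcal S$ is exactly the singular set.

Finally, $X$ contains an $(n+1)$-cube and is a countable union of compact sets of dimension at most $n+1$. The countable sum theorem [HW] gives $\dim_{\rm top}X=n+1$. ∎

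### Proof of Corollary C

Fix one dimension $n_0$ from Theorem A, with its manifold $\mathcal M_1$ and cone $X$, and let $c=1/n_0$. Put $k=\ell-n$, so that $kn_0\le n$. The product of $k$ copies of $\mathcal M_1$ and $n-kn_0$ two-dimensional paraboloids has positive Ricci curvature. One of its asymptotic cones is
$$X^k\times[0,\infty)^{\,n-kn_0}.$$
This space has an open subset that is a Riemannian $n$-manifold, so its essential dimension is $n$. It contains an $\ell$-cube and is a countable union of compact subsets of manifolds of dimension at most $\ell$. Hence its topological dimension is $\ell$. ∎

### Proof of Theorem B

For $j\le2$, round the frequencies used above up to integers. Condition (1) still holds. On $\{t\le0\}$, all our functions are now $2\pi$-periodic in each $x_l$. For $J\le-1$, the quotient
$$(\mathcal M_\varepsilon\cap\{t\le0\})/(2\pi\mathbb Z)^{2q}$$
is a compact connected manifold with boundary and positive Ricci curvature.

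Its collar $\{-\frac14\le t\le0\}$ is $Q\times S^q\times S^m$, where $Q=[-\frac14,0]\times\Sigma$ and the closed manifold $\Sigma$ does not depend on $\varepsilon$. The metric there is
$$g_\varepsilon+\varepsilon\,a_\varepsilon^2\,g_{S^q}+\varepsilon^{2(1-\alpha-\gamma)}\,b^2\,g_{S^m},\qquad a_\varepsilon=2e^w\sqrt{r-\varepsilon},\quad b=\eta e^{-\tilde f/m}.$$
As $\varepsilon\to0$, the data $g_\varepsilon,a_\varepsilon,b$ converge smoothly on $Q$ to a metric and two positive functions.

Use a fixed cutoff in $t$ to interpolate linearly between these data near $t=-\frac14$ and the data $dt^2+g_\Sigma,\,1,\,1$ near $t=0$. Here $g_\Sigma$ is any fixed metric on $\Sigma$. Then double along the boundary. This gives smooth closed manifolds $\widehat{\mathcal M}_\varepsilon$ of dimension $N=D+m$.

The modified data still converge smoothly. In the Ricci curvature of a doubly warped product, multiplying the warping functions by constants changes only the positive terms that come from the intrinsic curvature of the spheres. Hence the Ricci curvature on the collar has a lower bound independent of $\varepsilon$. Elsewhere it is positive. After one fixed rescaling, $\operatorname{Ric}\ge-1$.

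The proof of Lemma 7 applies to the doubles, for the following reasons.

- The modified orbit space metrics are uniformly bi-Lipschitz to the original ones and still decrease as $\varepsilon\downarrow0$.
- The orbit diameters tend to zero uniformly.
- The paths used for (17) stay at height $\lesssim r+r'+|x-x'|$. So (17) remains valid in each half when this quantity is small.
- The maps $r$ and $x$ are uniformly Lipschitz, since $e^w\gtrsim1$ for $r\le1$.

Thus $\widehat{\mathcal M}_\varepsilon$ converges to a space $\widehat X$ homeomorphic to the double of
$$(\overline\Omega\cap\{r\le1\})/(2\pi\mathbb Z)^{2q}$$
along $\{r=1\}$. The open subset $\{r>0\}$ is a Riemannian $n$-manifold, so $\widehat X$ has essential dimension $n$.

The set $\{r=0\}$ consists of two copies of the torus $\mathbb T^{n+1}=\mathbb R^{2q}/(2\pi\mathbb Z)^{2q}$. The continuous map $x:\widehat X\to\mathbb T^{n+1}$ restricts to a homeomorphism on each copy, so each copy is a retract of $\widehat X$. The assertions about homology and cohomology follow.

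Finally, the quotients of $\widehat{\mathcal M}_\varepsilon$ by $O(q+1)\times O(m+1)$ are compact topological $n$-manifolds with boundary, and they also converge to $\widehat X$. They are $\mathrm{RCD}(-1,N)$ spaces, because this condition passes to quotients by compact groups of measure-preserving isometries [GKMS]. ∎

## 6. Remaining questions

The construction requires $n$ to be large, and I have not computed the threshold. By [KL, BD], the least essential dimension in which $\dim_{\rm top}>n$ can occur is at least three. Its value remains open. It also remains open whether $\dim_{\rm top}$ is bounded by a function of $n$ alone, independently of $N$. By Corollary C, such a function must be at least $\lfloor(1+c)n\rfloor$.
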